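# Absolutely continuous homeomorphisms, the unitary group, and complete orbit equivalence relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that conjugacy in the group of bi-absolutely continuous homeomorphisms of the Cantor space is a complete orbit equivalence relation. The same construction shows that every Polish group is a quotient of a closed subgroup of the unitary group, answering a question of Kechris. We also answer all four questions of Hevessy and Vejnar. The bi-absolutely continuous hyperspace relations on the interval and on the Cantor space are not complete. The hyperspace and conjugacy relations of $C^1$ interval diffeomorphisms are complete analytic sets.

## 1. Introduction

For a group $G$ of homeomorphisms of a compact metrizable space, let $E^H_G$ be its orbit relation on the nonempty closed sets, and let $E^C_G$ be conjugacy in $G$. Let $\lambda$ be Lebesgue measure on $[0,1]$, or the usual product measure on $2^{\mathbb N}$ or $Q=[0,1]^{\mathbb N}$. Let $\mathrm{AC}(X)$ be the Polish group of homeomorphisms preserving the class of $\lambda$ (increasing ones if $X=[0,1]$). Let $\mathrm{Diff}$ be the group of increasing $C^1$ diffeomorphisms of $[0,1]$. We write $E_{S_\infty}$ for the universal orbit relation of $S_\infty$, and $E_{G_\infty}$ for the complete orbit relation of Polish group actions.

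### Previous results

Hevessy and Vejnar [HV] proved that

- $E_{S_\infty}<_B E^H_{\mathrm{AC}([0,1])}\sim_B E^C_{\mathrm{AC}([0,1])}$ and $E_{S_\infty}<_B E^H_{\mathrm{AC}(2^{\mathbb N})}$;
- $c_0$ reduces to $E^H_{\mathrm{Diff}}$ and $E^C_{\mathrm{Diff}}$, while $E_{S_\infty}$ reduces to neither;
- $E^H_{\mathrm{AC}(Q)}\sim_B E_{G_\infty}$, although $\mathrm{AC}(Q)$ has a faithful unitary representation and so is not a universal Polish group.

They ask whether the two relations of $\mathrm{Diff}$ are Borel (Questions 1 and 2), and whether the hyperspace relations of $\mathrm{AC}([0,1])$ and $\mathrm{AC}(2^{\mathbb N})$ fail to be complete (Questions 3 and 4). For the full homeomorphism group of $2^{\mathbb N}$, conjugacy is bireducible with $E_{S_\infty}$ [CG].

The first non-universal group inducing a complete relation is due to Ding, Li and Peng [DLP]. Gao and Pestov [GP] record the problem of whether the unitary group $U(\ell^2)$ induces one. Kechris asked, more strongly, whether every Polish group is a quotient of a closed subgroup of $U(\ell^2)$; see [Us, PU]. The abelian case was proved in [GP, Us]. To my knowledge both general problems have remained open.

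### New results

**Theorem A.** $E^C_{\mathrm{AC}(2^{\mathbb N})}\sim_B E_{G_\infty}$.

**Theorem B.** Every Polish group is a topological quotient of a Polish group that embeds as a closed subgroup in both $U(\ell^2)$ and $\mathrm{AC}(2^{\mathbb N})$. Consequently, some Borel action of $U(\ell^2)$ induces a complete orbit equivalence relation.

Let $E_{\lim}$ be the coset relation on $\mathbb R^{\mathbb N\times\mathbb N}$ of the subspace
$$\{x:\ \lim_n x_{k,n}\text{ exists for every }k,\ \text{and }\lim_k\lim_n x_{k,n}=0\}.$$
Writing $l_k=\lim_nx_{k,n}$, the map $x\mapsto((l_k),(x_{k,n}-l_k))$ identifies this subspace with the separable Fréchet space $c_0\times c_0^{\mathbb N}$. So $E_{\lim}$ is an orbit relation.

**Theorem C.** We have $c_0\not\le_B E^H_{\mathrm{AC}(2^{\mathbb N})}$ and $E_{\lim}\not\le_B E^H_{\mathrm{AC}([0,1])}$. Hence each of $E^H_{\mathrm{AC}(2^{\mathbb N})}$, $E^H_{\mathrm{AC}([0,1])}$ and $E^C_{\mathrm{AC}([0,1])}$ lies strictly between $E_{S_\infty}$ and $E_{G_\infty}$.

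**Theorem D.** $E^H_{\mathrm{Diff}}$ and $E^C_{\mathrm{Diff}}$ are complete analytic sets. In particular, they are not Borel.

The second sentence of Theorem C follows from the first and the results of [HV] above. Theorem C also strengthens Wang's recent theorem [Wa] that $c_0$ does not reduce to measure equivalence. Indeed, equivalence of nonatomic measures of full support reduces to $E^H_{\mathrm{AC}(2^{\mathbb N})}$ [HV]. General measures reduce to this case by $\mu\mapsto\frac12(\mu\times\lambda+\lambda\times\lambda')$, where $\lambda'$ is a biased coin measure.

### Background

Put $\ell(h)=\|h_*\lambda-\lambda\|$, the total variation norm. A sequence $h_k$ tends to the identity in $\mathrm{AC}(X)$ exactly when it does so uniformly and $\ell(h_k)\to0$. The Borel structure is that of uniform convergence. On the interval, $\ell(h)=\int|h'-1|\ge\|h-\mathrm{id}\|_\infty$. We use the following results.

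- **(F1)** Homeomorphism of nonempty compact subsets of $Q$ is bireducible with $E_{G_\infty}$ [Zi].
- **(F2)** Every Polish group embeds as a closed subgroup of the homeomorphism group $\mathcal H(Q)$ (Uspenskij; see [Ke, 9.18]).
- **(F3)** If $\nu$ is a nonatomic probability measure of full support on a Cantor space, some homeomorphism onto $2^{\mathbb N}$ carries $\nu$ to a measure equivalent to $\lambda$. It induces a topological isomorphism of the corresponding groups $\mathrm{AC}$ [HV, §4.2].

## 2. Labelled cubes

We construct a Lipschitz map from a weighted Hamming cube into $C(K)$ that is unique up to a symmetry of the cube. The approximate back-and-forth argument is modelled on the Kubiś–Solecki proof of uniqueness of the Gurariĭ space [KS].

Fix a countable set $W$ and a *level* function $\mathrm{lev}:W\to\mathbb N$ with all fibres infinite. For $y\subseteq W$ put
$$|y|=\sum_{w\in y}2^{-\mathrm{lev}(w)},\qquad y_{\le n}=\{w\in y:\mathrm{lev}(w)\le n\}.$$
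Let $Y=\{y\subseteq W:|y|<\infty\}$, and put
$$d(y,z)=|y\triangle z|,\qquad d_n(y,z)=|(y\triangle z)_{\le n}|.$$
The metric $d$ is complete and the finite sets are dense. For $y\in Y$, each $y_{\le n}$ is finite.

Let $\mathbb A$ be the group of isometries $\alpha(y)=\sigma(y)\triangle t$, where $t\in Y$ and $\sigma$ is a level-preserving permutation of $W$. Give it the topology of pointwise convergence on $Y$. This amounts to convergence of $t$ in $Y$ and pointwise convergence of $\sigma$, so $\mathbb A$ is Polish.

For finite $A,B\subseteq W$, a *face map* $\mathcal P(A)\to\mathcal P(B)$ is a map $a\mapsto\sigma(a)\triangle t$, where $\sigma:A\to B$ is a level-preserving injection and $t\subseteq B$. Face maps preserve $d$ and every $d_n$.

Let $K\subseteq Q$ be nonempty and compact, and let $C(K)$ be the real Banach space. A *labelling* of $Z\subseteq Y$ over $K$ is a system $L=(p,(\delta_n)_{n\in\mathbb N})$, with $p:Z\to C(K)$ and $\delta_n:Z^2\to2^{-n}\mathbb Z$, such that

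- **(L1)** $\|p(y)-p(z)\|\le d(y,z)$;
- **(L2)** $|\delta_n(y,z)-\delta_n(y',z')|\le d_n(y,y')+d_n(z,z')$;
- **(L3)** $\delta_n(y,z)\to\|p(y)-p(z)\|$ as $n\to\infty$.

Labellings pull back along face maps and elements of $\mathbb A$; we write $f^*L$. For labellings of the same finite set, let $\Delta(L,L')$ be the least $\varepsilon\ge0$ such that, everywhere,
$$\|p-p'\|\le\varepsilon,\qquad |\delta_n-\delta'_n|\le\varepsilon\ \text{ for all }n,\qquad \delta_n=\delta_n'\ \text{ whenever }2^{-n}>\varepsilon .$$
This is a metric. When one labelling has a larger domain, we restrict it without comment. Write $\lfloor u\rfloor_n=2^{-n}\lfloor2^nu\rfloor$, and let $\operatorname{med}$ denote the median of three numbers.

**Lemma 2.1.** Let $A$ be finite, and let $Z_0\ne\emptyset$ and $Z_1$ be disjoint labelled subsets of $\mathcal P(A)$. Suppose (L1) holds on $Z_0\cup Z_1$ and (L2) holds on $\Pi=Z_0^2\cup Z_1^2$. Then the two labellings extend to one labelling of $\mathcal P(A)$.

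*Proof.* We use McShane's extension formulas. Put
$$p(y)=\min_{z\in Z_0\cup Z_1}\bigl(p(z)+d(y,z)\bigr),$$
with the minimum taken pointwise on $K$. This extends $p$ and satisfies (L1).

Let $u(y,z)=\|p(y)-p(z)\|$. Put $u_n=\lfloor u\rfloor_n$ if $n$ is at least every level in $A$, and $u_n=0$ otherwise. In the first case $d=d_n$ takes values in $2^{-n}\mathbb Z$. So $u_n$ always satisfies (L2). Define
$$\delta_n^+(y,z)=\min_{(y',z')\in\Pi}\bigl(\delta_n(y',z')+d_n(y,y')+d_n(z,z')\bigr).$$
Define $\delta_n^-$ similarly, taking the maximum and subtracting the distances.

Then $\operatorname{med}(\delta_n^-,u_n,\delta_n^+)$ takes values in $2^{-n}\mathbb Z$, satisfies (L2), and equals $\delta_n$ on $\Pi$. Since $\delta_n\to u$ on $\Pi$ and $u$ is 1-Lipschitz in each variable, $\lim\delta_n^-\le u\le\lim\delta_n^+$. This gives (L3). ∎

Call a labelling $L$ of $Y$ *rich* if $p(\emptyset)=0$, all $\delta_n(\emptyset,\emptyset)=0$, and the following holds.

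> **(R)** Let $f:\mathcal P(A)\to\mathcal P(B)$ be a face map, let $M$ label $\mathcal P(B)$, and suppose $\Delta(f^*M,L)<2^{-N}$ with $N\in\mathbb N$. For every $\varepsilon>0$ there are a face map $g$ defined on $\mathcal P(B)$ and $w\in W$ of level $N$ such that
> $$\Delta(g^*L,M)<\varepsilon,\qquad g(f(a))=a\triangle\{w\}\quad(a\subseteq A).$$

If $L$ is rich, then $p(Y)$ is dense in $C(K)$. Indeed, given $q\in C(K)$, take a finite $B$ with $|B|>\|q\|$. Lemma 2.1 gives a labelling of $\mathcal P(B)$ with zero labels at $\emptyset$ and $p(B)=q$. Apply (R) to the inclusion $\mathcal P(\emptyset)\subseteq\mathcal P(B)$.

**Lemma 2.2.** There are rich labellings $L^K=(p^K,(\delta^K_n))$ over $K$ such that $K\mapsto\delta_n^K(a,b)$ is Borel for all $n$ and all finite $a,b$.

*Proof.* Fix a countable dense $D\subseteq C(Q)$ containing $0$ and closed under minima and addition of rational constants. A *code* on $\mathcal P(B)$ consists of a 1-Lipschitz map $p:\mathcal P(B)\to D$, an integer $m$ exceeding all levels in $B$, and functions $\delta_n:\mathcal P(B)^2\to2^{-n}\mathbb Z$ for $n<m$ satisfying (L2). There are countably many codes. A code determines a labelling over each $K$: restrict the values of $p$ to $K$, and put $\delta_n(a,b)=\lfloor\|p(a)-p(b)\|_{C(K)}\rfloor_n$ for $n\ge m$.

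Coded labellings are $\Delta$-dense. To approximate a labelling, choose $q_c\in D$ close to $p(c)$ on $K$, use the map $b\mapsto\min_c(q_c+d(b,c))$, and keep $\delta_0,\dots,\delta_{m-1}$ for a large $m$. Thus it suffices to arrange (R), with $g^*L=M$, for coded $M$.

Enumerate all triples $(f,\text{code},N)$. We label an increasing sequence of finite cubes, starting with zero labels on $\mathcal P(\emptyset)$. At stage $k$, consider the $k$th triple, with coded labelling $M$ and
$$f:\mathcal P(A)\to\mathcal P(B),\qquad f(a)=\sigma(a)\triangle t.$$
First use Lemma 2.1, with $Z_1=\emptyset$, to enlarge the labelled cube to some $\mathcal P(W')$, where $W'$ contains $A$ and the $k$th element of $W$.

Choose a level-preserving injection $\tau:B\to W$ with $\tau\sigma=\mathrm{id}_A$ and $\tau(B\setminus\sigma A)\cap W'=\emptyset$. Choose $w\notin W'\cup\tau B$ of level $N$. Put
$$g(b)=\tau(b\triangle t)\cup\{w\},\qquad \bar b=g(b)\cap A .$$
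Then $g(f(a))=a\triangle\{w\}$. For $y\subseteq W'$ and $b\subseteq B$,
$$d(y,g(b))=d(y,\bar b)+2^{-N}+d(f(\bar b),b).\tag{1}$$
The same identity holds for $d_n$, with the middle term omitted when $n<N$.

Suppose $\Delta(f^*M,L)<2^{-N}$. Transport $M$ by $g$ to $Z_1=g(\mathcal P(B))$, and let $Z_0=\mathcal P(W')$. On $\mathcal P(A)$, the labels of $L$ and $f^*M$ differ by less than $2^{-N}$, and their functions $\delta_n$ agree for $n<N$. So (1) and the triangle inequality give the hypotheses of Lemma 2.1. Extend to $\mathcal P(W'\cup\tau B\cup\{w\})$. If the inequality for $\Delta$ fails, extend to the same cube using $Z_1=\emptyset$.

This labels all finite sets. Extend $p$ to $Y$ by continuity, and put $\delta_n(y,z)=\delta_n(y_{\le n},z_{\le n})$. Property (L3) persists by equicontinuity. The resulting labelling is rich.

All choices of coordinates can be made independently of $K$. For $q\in D$, the number $\|q\|_{C(K)}$ is continuous in $K$. By induction and the explicit formulas of Lemma 2.1, each label $p(a)$ is the restriction of a member of $D$ that is Borel in $K$, and each $\delta_n(a,b)$ and each test is Borel in $K$. ∎

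**Lemma 2.3.** If $L,L'$ are rich over the same $K$, then $\alpha^*L'=L$ for some $\alpha\in\mathbb A$.

*Proof.* Put $L_k=L$ for even $k$ and $L_k=L'$ for odd $k$. We construct face maps
$$f_k:\mathcal P(A_k)\to\mathcal P(A_{k+1}),\qquad f_k(a)=\sigma_k(a)\triangle t_k,$$
and elements $w_k$ of level $k$, such that
$$\Delta(f_k^*L_{k+1},L_k)<2^{-k},\qquad f_{k+1}f_k(a)=a\triangle\{w_k\}.\tag{2}$$
Start with $A_0=A_1=\emptyset$. Given $f_k$, obtain $f_{k+1}$ from (R) for $L_k$, with $M=L_{k+1}|\mathcal P(A_{k+1})$, $N=k$ and $\varepsilon=2^{-k-1}$. Enlarge $A_{k+2}$ to contain $A_k$ and the first $k$ elements of $W$.

By (2), $\sigma_{k+1}\sigma_k=\mathrm{id}_{A_k}$, so $\sigma_{k+2}$ extends $\sigma_k$. Thus $\sigma=\bigcup_k\sigma_{2k}$ is a level-preserving permutation, with inverse $\bigcup_k\sigma_{2k+1}$. Computing $f_{k+2}f_{k+1}f_k(\emptyset)$ in two ways gives
$$t_{k+2}\triangle\{\sigma_{k+2}(w_k)\}=t_k\triangle\{w_{k+1}\}.$$
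Hence $t_{2k}$ converges to some $t\in Y$. Put $\alpha(y)=\sigma(y)\triangle t$. For finite $a$ we have $f_{2k}(a)\to\alpha(a)$. Now (2) and continuity of the labels give $\alpha^*L'=L$. ∎

**Proposition 2.4.** The spaces $K$ and $K'$ are homeomorphic if and only if some $\alpha\in\mathbb A$ satisfies
$$\delta_n^{K'}(\alpha y,\alpha z)=\delta_n^K(y,z)\qquad(n\in\mathbb N;\ y,z\in Y).\tag{3}$$

*Proof.* A homeomorphism transports $L^{K'}$ to a rich labelling over $K$ with the same functions $\delta_n$. Lemma 2.3 then gives (3).

Conversely, by (3) and (L3), the map $p^K(y)\mapsto p^{K'}(\alpha y)$ is a well-defined isometry between dense subsets of $C(K)$ and $C(K')$. It extends to a surjective isometry. By the Mazur–Ulam and Banach–Stone theorems, $K$ and $K'$ are homeomorphic. ∎

## 3. Proofs of Theorems A and B

Let $\Omega=\mathcal P(W)$ with the product topology. Let $\mu$ be the product measure under which $w\in\omega$ has probability $r_w<1/2$, where
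$$2\sqrt{r_w(1-r_w)}=\exp(-2^{-\mathrm{lev}(w)}).$$
It is nonatomic, has full support, and is invariant under level-preserving permutations.

For $t\subseteq W$, let $\mu_t$ be the image of $\mu$ under $\omega\mapsto\omega\triangle t$. The Hellinger affinity of $\mu_t$ and $\mu_{t'}$ is the product of the coordinate affinities, namely $e^{-|t\triangle t'|}$. Kakutani's theorem [Ka] gives
$$\mu_t\sim\mu\ \text{ if }|t|<\infty,\qquad \mu_t\perp\mu\ \text{ if }|t|=\infty.\tag{4}$$
So $\mathbb A$ acts on $\Omega$, by the same formula as on $Y$, preserving the class of $\mu$.

### Proof of Theorem B

Hellinger distance and total variation define the same topology, so $\|\mu_t-\mu\|\to0$ exactly when $|t|\to0$. Hence $\mathbb A$ embeds topologically in $\mathrm{AC}(\Omega,\mu)$, which is isomorphic to $\mathrm{AC}(2^{\mathbb N})$ by (F3).

For $y\in Y$ let $\xi_y=\sqrt{d\mu_y/d\mu}\in L^2(\mu)$. The Koopman unitary of $\alpha$ sends $\xi_y$ to $\xi_{\alpha y}$, and
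$$\|\xi_y-\xi_z\|^2=2-2e^{-d(y,z)}.$$
So the representation on the closed span of the $\xi_y$ is a topological embedding of $\mathbb A$ in $U(\ell^2)$. Both images are closed, since $\mathbb A$ is Polish.

Take a rich labelling $L=(p,(\delta_n))$ over $Q$, and consider the closed subgroup
$$G=\{(\alpha,h)\in\mathbb A\times\mathcal H(Q):\ p(\alpha y)=p(y)\circ h^{-1}\text{ for all }y\in Y\}.$$
For each $h$, replacing $p(y)$ by $p(y)\circ h^{-1}$ gives another rich labelling. By Lemma 2.3, the projection $G\to\mathcal H(Q)$ is onto.

The projection $G\to\mathbb A$ is a topological embedding. Indeed, suppose $(\alpha_k,h_k)\in G$ and $\alpha_k\to1$. Then $q\circ h_k^{-1}\to q$ uniformly for all $q$ in the dense set $p(Y)$, hence for all $q\in C(Q)$. Thus $h_k\to1$.

By (F2), any Polish group is a closed subgroup of $\mathcal H(Q)$. Its preimage in $G$ is isomorphic to a closed subgroup of $\mathbb A$ and maps onto it. This surjection is open by the open mapping theorem for Polish groups.

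Finally, an action of a quotient is an action of the covering group with the same orbits. By Mackey's extension theorem [BK, Theorem 2.3.5], every orbit relation of a closed subgroup reduces to one of the ambient group. ∎

### Proof of Theorem A

Conjugacy is an orbit relation, so by (F1) it suffices to reduce homeomorphism of compacta to it. We encode the numbers $\delta_n^K(a,b)$ in a Cantor system.

**The space.** Let $S$ be the countable set of symbols of the following two kinds. Each symbol $s$ determines two closed subcubes $F_s^\pm\subseteq\Omega$.

- For $s=(w,i)\in W\times\{0,1\}$, put $F_s^-=F_s^+=\{\omega:1_\omega(w)=i\}$.
- For $s=(n,a,b)$, with $a,b\subseteq W_{\le n}$ finite, put $F_s^-=\{\omega:\omega_{\le n}=a\}$ and $F_s^+=\{\omega:\omega_{\le n}=b\}$.

The group $\mathbb A$ acts naturally on each kind of symbol, with $F^\pm_{\alpha s}=\alpha F_s^\pm$. Let $\bar S=S\cup\{\infty\}$ be the one-point compactification of $S$, and put $F^\pm_\infty=\Omega$. On the topological sum $\Sigma=\Omega\sqcup\bar S$ define
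$$R=(S\times\{\infty\})\cup\bigcup_{s\in\bar S}\bigl((F_s^-\times\{s\})\cup(\{s\}\times F_s^+)\bigr).$$
The union of $R$ and the diagonal is closed.

For $(u,v)\in R$ and $j\in\mathbb Z$, let $[u,v]_j\in\Sigma^{\mathbb Z}$ equal $u$ at coordinates below $j$ and $v$ elsewhere. Let $Z$ consist of these sequences and the constant sequences, which we identify with $\Sigma$. Then $Z$ is compact and zero-dimensional, and $\mathbb A$ acts on it coordinatewise.

**The measure.** Give each subcube $F=F_s^\pm$ the measure $\mu^F$ obtained by using the factors of $\mu$ on its free coordinates. By Kakutani's theorem, $\alpha_*\mu^F\sim\mu^{\alpha F}$ for $\alpha\in\mathbb A$.

The space $Z$ is a countable disjoint union of the following pieces: $\Omega$, the points of $\bar S$, the points $[s,\infty]_j$ with $s\in S$, and the copies of subcubes
$$\{[\omega,s]_j:\omega\in F_s^-\},\qquad\{[s,\omega]_j:\omega\in F_s^+\}\qquad(s\in\bar S,\ j\in\mathbb Z).$$
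Let $\nu$ be a convex combination, with all coefficients positive, of the measures on these pieces. It has full support and its class is $\mathbb A$-invariant. By (F3), we may work in the fixed measured Cantor space $(Z\times2^{\mathbb N},\nu\times\lambda)$.

**The maps.** For $\chi:S\to\{1,2,\dots\}$, let $T_\chi$ be the left shift on $Z$, except that
$$T_\chi[s,\infty]_j=[s,\infty]_{j-\chi(s)}\qquad(s\in S).$$
These exceptional points are isolated in $Z$. If a sequence of distinct exceptional points converges, its limit is a constant sequence, and the images have the same limit. So $T_\chi$ is a homeomorphism. It preserves the class of $\nu$. The sets $\{[s,\infty]_j:j\in\mathbb Z\}$ shrink to $\infty$ as $s\to\infty$, so $\chi\mapsto T_\chi$ is continuous for uniform convergence.

Using a fixed injective coding by positive integers, let
$$\chi_K(w,i)\ \text{ code }\ (0,\mathrm{lev}(w)),\qquad \chi_K(n,a,b)\ \text{ code }\ (1,n,\delta_n^K(a,b)).$$
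The map $K\mapsto T_{\chi_K}\times\mathrm{id}$ is Borel by Lemma 2.2. We show that it is a reduction.

If $K$ and $K'$ are homeomorphic, take $\alpha$ as in (3). Then $\alpha\times\mathrm{id}$ is a conjugacy preserving the measure class.

Conversely, let $\Phi$ be such a conjugacy. Join each point to the limits of its forward and backward orbits. The connected components of the resulting graph are the fibres $Z\times\{c\}$. Hence
$$\Phi(z,c)=(\phi_c(z),\psi(c)),$$
where $\psi$ is a homeomorphism and each $\phi_c$ conjugates $T_{\chi_K}$ to $T_{\chi_{K'}}$.

The fixed points of $T_\chi$ form $\Sigma$. The pairs (backward limit, forward limit) of the other points form $R$. Also, $S$ is the set of isolated points of $\Sigma$, and exactly $\chi(s)$ orbits run from $s$ to $\infty$. Thus $\phi_c$ preserves $S$, $\infty$ and $\Omega$, and
$$\chi_{K'}(\phi_cs)=\chi_K(s),\qquad \phi_c(F_s^\pm)=F^\pm_{\phi_cs}.\tag{5}$$
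Apply (5) to the symbols $(w,i)$. It shows that $\phi_c(\omega)=\sigma_c(\omega)\triangle t_c$ on $\Omega$, for a level-preserving permutation $\sigma_c$ and some $t_c\subseteq W$.

The map $\Phi$ preserves the class of $\mu\times\lambda$ on $\Omega\times2^{\mathbb N}$. By uniqueness of disintegration over the second coordinate, $\mu_{t_c}=(\phi_c)_*\mu\ll\mu$ for almost every $c$. For such a $c$, (4) shows that $\alpha=\phi_c|\Omega$ belongs to $\mathbb A$. Now (5), applied to the symbols $(n,a,b)$, gives (3). So $K$ and $K'$ are homeomorphic. ∎

## 4. Proof of Theorem C

### 4.1 Two category lemmas

Let $J$ be countable and $X=\mathbb R^{\mathbb N\times J}$. The *support* of $x\in X$ is the set of $k$ for which the row $x_{k,\cdot}$ is nonzero. Let $\Lambda\subseteq X$ be a linear subspace carrying a finer separable Fréchet topology, and let $D\subseteq\Lambda$ be a countable $\mathbb Q$-subspace.

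Let a Polish group $H$ act continuously on a Polish space. Let $f$ be a Borel map from $X$ to that space such that $f(x+z)\in Hf(x)$ for all $x\in X$ and $z\in\Lambda$.

The first lemma is a form of Hjorth's orbit continuity lemma [Hj, Chapter 3].

**Lemma 4.1.** There is a $D$-invariant dense $G_\delta$ set $C\subseteq X$ on which $f$ is continuous, with the following property. For each $x\in C$ and each neighbourhood $V$ of $1$ in $H$, there are neighbourhoods $U$ of $x$ in $X$ and $B$ of $0$ in $\Lambda$ such that
$$y,y'\in U\cap C,\quad y'-y\in B\quad\Longrightarrow\quad f(y')\in Vf(y).$$

*Proof.* Let $V$ and $B$ range over countable bases of symmetric open identity neighbourhoods. The sets
$$S(V,B)=\{x:\ f(x+z)\in V^2f(x)\text{ for comeager many }z\in B\}$$
are analytic [Ke, 29.22], so they have the Baire property.

Fix $x$, $V$ and a dense sequence $(h_i)$ in $H$. The analytic sets $\{z:f(x+z)\in Vh_if(x)\}$ cover $\Lambda$. So comeager many $z$ lie in one of these sets that is comeager near $z$. For such $z$ we have $x+z\in\bigcup_BS(V,B)$. By Kuratowski–Ulam, $\bigcup_BS(V,B)$ is comeager in $X$.

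Choose a $D$-invariant dense $G_\delta$ set $C$ inside all these unions, such that $f|C$ is continuous and every $S(V,B)\cap C$ is open in $C$. If $y,y'\in S(V,B)$ and $y'-y\in B$, a generic point of $(y+B)\cap(y'+B)$ shows that $f(y')\in V^4f(y)$. This suffices. ∎

**Lemma 4.2.** Let $Z\subseteq D$ consist of vectors of finite support, and let $Z_N$ consist of those supported in $[N,\infty)$. Suppose that
$$T(V,N)=\{x:\ \exists z\in Z_N\ \ f(x+z)\in Vf(x)\}$$
is comeager for all $N$ and all open $V\ni1$. Then there are $x\in X$ and $z_0,z_1,\ldots\in Z$ with pairwise disjoint supports such that $f(x+\sum_jz_j)\in Hf(x)$.

*Proof.* Shrink $C$ to a $D$-invariant dense $G_\delta$ set contained in every $T(V,N)$. Fix complete compatible metrics on $C$ and $H$. Start with $x_0\in C$ and $h_0=1$.

Suppose $f(x_j)=h_jf(x_0)$. Choose $V$ so that $Vh_j$ lies within $2^{-j}$ of $h_j$. Choose $N$ beyond all earlier supports, so large that $x_j+Z_N$ lies within $2^{-j}$ of $x_j$ in $C$. Take $z_j\in Z_N$ and $h_{j+1}\in Vh_j$ with $f(x_j+z_j)=h_{j+1}f(x_0)$, and put $x_{j+1}=x_j+z_j$. Both $(x_j)$ and $(h_j)$ converge, and continuity finishes the proof. ∎

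### 4.2 The Cantor space

Let $H=\mathrm{AC}(2^{\mathbb N})$. For a finite clopen partition $\mathcal U$, let $H_{\mathcal U}$ be the subgroup preserving each piece. The sets
$$V(\mathcal U,\varepsilon)=\{h\in H_{\mathcal U}:\ell(h)<\varepsilon\}$$
form a base at the identity.

The next lemma is an analogue of the Haagerup–Størmer formula for distances between unitary orbits of states [HS].

**Lemma 4.3.** Let $G$ be the stabilizer in $H_{\mathcal U}$ of a closed set. On any finite set of probability measures equivalent to $\lambda$, the pseudometric
$$\rho(\mu,\nu)=\inf_{g\in G}\|g_*\mu-\nu\|$$
is induced by a map into an $L^1$ space.

*Proof.* Identify measures with their densities. Choose a countable subgroup $\Gamma\le G$ giving the same finitely many infima. Write $J_g=d(\lambda\circ g)/d\lambda$. After discarding an invariant null set, $\Gamma$ acts on $2^{\mathbb N}\times(0,\infty)$ by the Maharam extension
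$$g(x,s)=(gx,\ s/J_g(x)).$$
This action preserves $m=\lambda\times ds$. For a density $\phi$, put $S_\phi=\{(x,s):s<\phi(x)\}$. Then $gS_\phi=S_{g_*\phi}$.

Let $\hat\phi$ be the probability measure $E\mapsto m(E\cap S_\phi)$ on the $\Gamma$-invariant Borel sets. It suffices to prove that $\|\hat\phi-\hat\psi\|=\rho(\phi,\psi)$ on our finite set. The inequality $\le$ follows from invariance and $m(S_\phi\triangle S_\psi)=\|\phi-\psi\|_1$.

For the converse, fix $0<c<1$. Replacing $\phi$ by a $\Gamma$-translate, assume
$$\|\phi-\psi\|_1<\rho(\phi,\psi)+c^3.\tag{6}$$
Put
$$A=\{(x,s):\psi(x)+c\phi(x)<s<(1-c)\phi(x)\},$$
and define $B$ by interchanging $\phi$ and $\psi$. Then $A\subseteq S_\phi\setminus S_\psi$ and $B\subseteq S_\psi\setminus S_\phi$. Their union omits measure at most $4c$ from $S_\phi\triangle S_\psi$.

Enumerate $\Gamma=\{g_0,g_1,\dots\}$. Recursively, let $X_i$ be the Borel set of all $x\notin\bigcup_{j<i}X_j$ such that $g_ix\notin\bigcup_{j<i}g_jX_j$ and $(x,s)\in A\cap g_i^{-1}B$ for some $s$. We have $X_i\subseteq\{\phi>\psi\}$ and $g_iX_i\subseteq\{\phi<\psi\}$, so all these sets are disjoint. Let $\theta$ be the involution exchanging $X_i$ and $g_iX_i$ by $g_i^{\pm1}$, and fixing all other points. Put
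$$M=\int_{\bigcup X_i}\phi\,d\lambda+\int_{\bigcup g_iX_i}\psi\,d\lambda.$$

Let $x\in X_i$ with witness $s$, and write $y=g_ix$ and $J=J_{g_i}(x)$. The intervals $(\psi(x),\phi(x))$ and $(J\phi(y),J\psi(y))$ both contain $((1-c)s,(1+c)s)$. Their overlap therefore has length at least
$$2cs\ge c^2\bigl(\phi(x)+J\psi(y)\bigr).$$
After the change of variables $y=g_ix$, the joint contribution of $x$ and $y$ to $\|\phi-\psi\|_1$ is the sum of the lengths of these intervals. Their contribution to $\|\theta_*\phi-\psi\|_1$ is
$$|J\phi(y)-\psi(x)|+|\phi(x)-J\psi(y)|,$$
the length of the symmetric difference. Hence
$$\|\theta_*\phi-\psi\|_1\le\|\phi-\psi\|_1-2c^2M.\tag{7}$$

Next, $\theta$ agrees with an element of $G$ outside a set of arbitrarily small measure. To see this, keep finitely many $X_i$ and approximate them from inside by compact sets. Enlarge these slightly to clopen sets $U_i$, with all $U_i$ and $g_iU_i$ disjoint. The involution exchanging $U_i$ and $g_iU_i$ by $g_i^{\pm1}$ belongs to $G$. So the left side of (7) is at least $\rho(\phi,\psi)$, and (6) gives $M\le c/2$.

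Remove from $A$ the part over $\bigcup X_i$, and from $B$ the part over $\bigcup g_iX_i$. Call the remainders $A'$ and $B'$. By the definition of the $X_i$, the invariant set $E=\Gamma A'$ misses $B'$. Therefore
$$\|\hat\phi-\hat\psi\|\ge\int(1_E-1_{E^c})(1_{S_\phi}-1_{S_\psi})\,dm\ge\|\phi-\psi\|_1-2(4c+M)\ge\rho(\phi,\psi)-9c .$$
Let $c\to0$. ∎

We also use the standard expander inequality [LLR]. There are a constant $\kappa$ and arbitrarily large connected 3-regular graphs with the following property. If a map of the vertices into $L^1$ gives every edge length at most $\delta$, then the mean distance between the images of two vertices is at most $\kappa\delta$.

**Proof that $c_0\not\le_BE^H_{\mathrm{AC}(2^{\mathbb N})}$.** Suppose $f$ is a reduction. Take $J$ to be a point and $\Lambda=c_0$. Let $D$ consist of the finitely supported rational vectors, and let $Z=\{z\in D:\|z\|_\infty\ge1\}$. An infinite disjoint sum of members of $Z$ is not in $c_0$. So by Lemma 4.2, some $T=T(V(\mathcal U,\varepsilon),N)$ is not comeager.

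Since $T$ is analytic, $T\cap O$ is meager for some nonempty open $O$. Choose $x\in C\cap O$ such that $x+D$ misses $T\cap O$. Apply Lemma 4.1 at $x$ to $V(\mathcal U,\delta)$, where $\delta=\varepsilon/(3\kappa)$. We obtain $U\subseteq O$ and $B$. Choose an integer $L$ such that $B$ contains the closed ball of radius $1/L$.

Take an expander in which more than half of all ordered pairs of vertices have distance at least $L$. Put $z_v=(\operatorname{dist}(v,u)/L)_u$, placed on coordinates beyond $N$ and so far out that all $x+z_v$ lie in $U$. Then $\|z_v-z_w\|_\infty=\operatorname{dist}(v,w)/L$.

Let $F_v=f(x+z_v)$. For adjacent vertices, $F_w\in V(\mathcal U,\delta)F_v$. By connectedness, $F_v=a_vF$ for one closed set $F$ and elements $a_v\in H_{\mathcal U}$. Let $G$ be the stabilizer of $F$ in $H_{\mathcal U}$, and put $\mu_v=(a_v^{-1})_*\lambda$. Since $\ell(a_wga_v^{-1})=\|g_*\mu_v-\mu_w\|$,
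$$\rho(\mu_v,\mu_w)=\inf\{\ell(h):h\in H_{\mathcal U},\ hF_v=F_w\}.$$

By Lemma 4.3 and the expander inequality, at least half of all pairs satisfy $\rho(\mu_v,\mu_w)\le2\kappa\delta<\varepsilon$. One such pair has $z_w-z_v\in Z_N$. Then $x+z_v\in T\cap O$, a contradiction. ∎

### 4.3 The interval

Now let $H=\mathrm{AC}([0,1])$. Boundaries are taken in $\mathbb R$. The obstruction here is a semicontinuity property.

**Lemma 4.4.** For every closed $F\subseteq[0,1]$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose $F'$ is closed and $u_n,v_n\in H$ satisfy
$$\ell(u_n)<\delta,\qquad v_nF=F',\qquad\|u_n-v_n\|_\infty\to0 .$$
Then $wF=F'$ for some $w\in H$ with $\ell(w)<\varepsilon$.

*Proof.* Put $\eta=\varepsilon/10$, and let $G$ be the stabilizer of $F$. Both $G$ and $\mathcal I=\{h\in H:hF=F'\}$ are closed under pointwise maxima and minima.

*Step 1: choice of $\delta$.* Take increasing finite sets $S_j\subseteq(0,1)\setminus\partial F$ with dense union. Let $R_j$ be the closed set of points fixed by every $g\in G$ that fixes $S_j$ pointwise. Put $R=\bigcup_jR_j$.

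If $t\notin R$, every interval around $t$ supports some $g\in G$ with $g\ge\mathrm{id}$ and $g(t)>t$. Indeed, choose $j$ so that this interval contains points $s<t<s'$ of $S_j$. Take an element of $G$ fixing $S_j$ and moving $t$. Replace it by the identity outside $[s,s']$, and take the maximum of the result and its inverse.

Fix $j_0$ with $\lambda(R\setminus R_{j_0})<\eta$. Choose $\delta<\eta$ so that the intervals $[s-2\delta,s+2\delta]$, for $s\in S_{j_0}$, are disjoint subsets of $(0,1)\setminus\partial F$ whose union $O$ has measure less than $\eta$.

*Step 2: a monotone limit.* Let $u_n,v_n$ be given. We may assume $\|v_n-\mathrm{id}\|_\infty<2\delta$. Precompose each $v_n$ with a piecewise linear homeomorphism supported in $O$, so that $v_n$ fixes $S_{j_0}$ pointwise. The maps $v_n$ remain in $\mathcal I$, and now they all agree on $R_{j_0}$.

By Helly's theorem, we may assume that $u_n$ converges pointwise to a nondecreasing function $\gamma$. Then $v_n\to\gamma$ off $O$. The variation of $\gamma-\mathrm{id}$ is at most $\delta$, so $\int|\gamma'-1|\le\delta$. In particular $\lambda\{\gamma'=0\}<\eta$. We can therefore choose a compact set
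$$P\subseteq\{t\notin R\cup O:\ 0<\gamma'(t)<\infty\}$$
such that $E=P\cup(R_{j_0}\setminus O)$ has measure greater than $1-4\eta$.

*Step 3: thin brackets.* We claim that for every $r>0$ there are $a\le b$ in $\mathcal I$ such that

1. $a\le\gamma\le b$ on $E$;
2. $a=b$ outside the $r$-neighbourhood of $P$;
3. $\|a-b\|_\infty\le r$ and $\|a^{-1}-b^{-1}\|_\infty\le r$.

Let $t\in P$. Since $\gamma$ is continuous at $t$, there is a closed interval $I_t$ around $t$, disjoint from $O$, such that $I_t$ and $\gamma(I_t)$ have diameter less than $r/2$. Choose $g_t$ supported in $I_t$ as in Step 1, and points $g_t^{-1}(t)<p<t<q<g_t(t)$. As $\gamma'(t)>0$, we have $\gamma(p)<\gamma(t)<\gamma(q)$. Thus there is a neighbourhood of $t$ on which, for all large $n$,
$$v_ng_t^{-1}<v_n(p)<\gamma<v_n(q)<v_ng_t .$$
Cover $P$ by finitely many such neighbourhoods, belonging to $t_1,\dots,t_k$. Take $n$ large enough for all of them, and so that each $v_n(I_{t_i})$ has length less than $r/2$. Then
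$$a=\min_iv_ng_{t_i}^{-1},\qquad b=\max_iv_ng_{t_i}$$
satisfy 1–3. On $R_{j_0}\setminus O$ both equal $v_n=\gamma$, because each $g_{t_i}$ fixes $S_{j_0}$. If $P$ is empty, take $a=b=v_n$.

*Step 4: the limit.* Take brackets $a_j\le b_j$ for $r=1/j$. Make them nested by recursively replacing $a_j$ and $b_j$ with
$$\operatorname{med}(a_{j-1},a_j,b_{j-1}),\qquad\operatorname{med}(a_{j-1},b_j,b_{j-1}).$$
This preserves membership in $\mathcal I$ and properties 1–3, since the inverse of a median of increasing homeomorphisms is the median of their inverses.

The nested brackets and their inverses converge uniformly. Their common limit $w$ is a homeomorphism with $wF=F'$ and $w=\gamma$ on $E$.

Off $P$, the map $w$ locally agrees with some $a_j$. Since $0<\gamma'<\infty$ on $P$, the set $P$ is a countable union of sets on which $w=\gamma$ is bi-Lipschitz. So $w$ and $w^{-1}$ preserve null sets, and $w\in H$. Finally, $w'=\gamma'$ almost everywhere on $E$, whence
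$$\ell(w)=2\int(1-w')^+\le2(\delta+4\eta)<\varepsilon .\qquad∎$$

**Proof that $E_{\lim}\not\le_BE^H_{\mathrm{AC}([0,1])}$.** Suppose $f$ is a reduction. Take $J=\mathbb N$, and let $\Lambda\cong c_0\times c_0^{\mathbb N}$ be the subspace defining $E_{\lim}$. Let $e^k$ and $e^{k,n}$ be the indicators of $\{k\}\times\mathbb N$ and $\{k\}\times[0,n)$. Let $D$ be their rational span, and let $Z=\{e^k:k\in\mathbb N\}$.

An infinite sum of distinct $e^k$ is not in $\Lambda$. So Lemma 4.2 gives a contradiction once we prove that, for comeager many $x$ and every $\varepsilon>0$,
$$f(x+e^k)\in\{h:\ell(h)<\varepsilon\}\,f(x)\quad\text{for all large }k.\tag{8}$$

Shrink $C$ so that the Borel map $y\mapsto\partial f(y)$ is also continuous on it. Fix $x\in C$, put $F=f(x)$, and take $\delta$ from Lemma 4.4.

The vector $e^{k,n}$ lies in the $k$th factor of $c_0^{\mathbb N}$. Hence $e^{k,n}\to0$ in $\Lambda$ as $k\to\infty$, uniformly in $n$. By Lemma 4.1, for every large $k$ there are $u_n\in H$ with
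$$\ell(u_n)<\delta,\qquad u_nF=f(x+e^{k,n})\qquad(n\in\mathbb N).$$
Fix such a $k$, and put $x'=x+e^k$ and $F'=f(x')$. We show that there are $h_n\in H$ tending uniformly to the identity with $h_nf(x+e^{k,n})=F'$. Lemma 4.4, with $v_n=h_nu_n$, then gives (8).

Given $r>0$, choose a finite $S\subseteq(0,1)\setminus\partial F'$ cutting $[0,1]$ into intervals shorter than $r$. Choose $\beta>0$ so that the intervals $[s-\beta,s+\beta]$, for $s\in S$, are disjoint subsets of $(0,1)$ that miss $\partial f(y)$ for all $y\in C$ near $x'$.

Apply Lemma 4.1 at $x'$ to $\{\ell<\beta\}$, obtaining $B$ and a sufficiently small convex $U$. If $y,y'\in U\cap C$ and $y'-y\in B$, then some $h$ with $\|h-\mathrm{id}\|_\infty<\beta$ sends $f(y)$ to $f(y')$. After precomposing with a piecewise linear map supported in the chosen intervals, we may assume that $h$ fixes $S$ pointwise.

For large $n$, the segment from $x+e^{k,n}$ to $x'$ lies in $U$. Divide it into finitely many equal steps belonging to $B$. All division points lie in $x+D\subseteq C$. Composing the corresponding maps gives an element of $H$ that sends $f(x+e^{k,n})$ to $F'$ and fixes $S$. It is therefore within $r$ of the identity. Since $r$ was arbitrary, the required $h_n$ exist. ∎

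This completes the proof of Theorem C.

## 5. Proof of Theorem D

Both relations are analytic. The set of trees $T\subseteq2^{<\mathbb N}$ having a branch with infinitely many ones is complete analytic [Ke, 27.3]. Given $T$, put $\varepsilon(s)=2^{-(\text{number of ones in }s)}$ for $s\in T$, and $\varepsilon(s)=1$ otherwise. Then $T$ has such a branch exactly when
$$\exists x\in2^{\mathbb N}\quad\varepsilon(x|n)\to0.\tag{9}$$
We reduce (9) to both relations at once.

### The closed sets

For $v\in\mathbb Z^{<\mathbb N}$, let $|v|$ be its length, $\|v\|$ the largest absolute value of an entry (with $\|\emptyset\|=0$), and $s(v)\in2^{<\mathbb N}$ its sequence of parities. Limits in $v$ are taken as $v$ leaves every finite set. Put
$$\kappa_v=c_{|v|}\bigl((|v|+1)^2+\|v\|\bigr)^{-|v|-1},\qquad \phi(v)=\frac{|v|+1}{|v|+1+\|v\|},$$
with positive constants $c_d$ chosen so that $\sum_v\kappa_v=1$.

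Suppose a map $g$ preserves lengths of sequences and changes each entry by at most $2$. Then
$$\Bigl|\log\frac{\kappa_{gv}}{\kappa_v}\Bigr|\le\frac{2(|v|+1)}{(|v|+1)^2+\min(\|v\|,\|gv\|)}\to0,\qquad|\phi(gv)-\phi(v)|\le\frac2{|v|+1+\|v\|}\to0.\tag{10}$$

Order $\mathbb Z^{<\mathbb N}$ lexicographically, with each sequence before its extensions. This order is dense. Let $J_v$ be the open interval of length $\kappa_v$ with left endpoint $\sum_{u<v}\kappa_u$.

For $i\in\{0,1\}$, define bits $b_i(v)\in\{0,1\}$ by
$$b_i(\emptyset)=i,\qquad b_i(v^\frown(2j+e))\equiv j+e\,b_i(v)\pmod 2\qquad(j\in\mathbb Z,\ e\in\{0,1\}).$$
This recursion adapts the standard OR construction for graph isomorphism. Put
$$\theta_i(v)=b_i(v)\,\varepsilon(s(v))\,\phi(v)\in[0,1].$$

Fix an injection $N:2^{<\mathbb N}\to\{1,2,\dots\}$. Cut the first half of $J_v$ into two intervals, of lengths $\kappa_v(2+\theta_i(v))/8$ and $\kappa_v(2-\theta_i(v))/8$. Cut the second half into $N(s(v))$ equal intervals. Let $F_i$ be the complement in $[0,1]$ of all the resulting open intervals. It is a closed null set containing $0$ and $1$.

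### The diffeomorphisms

We use Yoccoz's charts; see [Na]. For an open interval $I$ of length $a$, let $y_I:\mathbb R\to I$ be the increasing diffeomorphism with
$$y_I'(u)=\frac1{\pi(a^{-2}+u^2)} .$$
Direct differentiation gives two facts.

- The map $t\mapsto y_I(y_I^{-1}(t)+1)$ has derivative between $e^{-a}$ and $e^a$.
- The map $y_{I'}\circ y_I^{-1}$ has derivative between $1$ and $(\lambda(I')/\lambda(I))^2$.

Both derivatives tend to $1$ at the ends of $I$.

Let $f_i$ be the identity on $F_i$ and the first of these maps on each gap of $F_i$. The derivatives on the gaps, extended by $1$ on $F_i$, form a positive continuous function. Since $F_i$ is null, $f_i$ is its indefinite integral. So $f_i\in\mathrm{Diff}$, and its fixed set is $F_i$.

On $J_v$ the construction depends on just one bit of $T$, and $|\log f_i'|\le\kappa_v$. Hence $F_i$ and $f_i$ depend continuously on $T$.

A conjugacy from $f_0$ to $f_1$ carries $F_0$ to $F_1$. It therefore suffices to prove the next two implications.

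### If (9) holds, then $f_0$ and $f_1$ are conjugate

Any integers $m_v$ define an order automorphism $g$ of $\mathbb Z^{<\mathbb N}$ by
$$g(\emptyset)=\emptyset,\qquad g(v^\frown n)=g(v)^\frown(n+2m_v).\tag{11}$$
Its *mismatch* $\beta(v)=b_1(gv)-b_0(v)\bmod2$ satisfies
$$\beta(\emptyset)=1,\qquad\beta(v^\frown(2j+e))\equiv m_v+e\beta(v)\pmod 2.\tag{12}$$

Let $x$ witness (9). Recursively, put $m_v=0$ if $\beta(v)=0$, and $m_v=1-x(|v|)$ if $\beta(v)=1$. By (12), $\beta(v)=1$ exactly when $s(v)$ is an initial segment of $x$.

Along these nodes, $\varepsilon(s(v))\phi(v)\to0$: the first factor is small at large depth, and the second tends to zero at each fixed depth. Together with (10), this gives
$$\theta_1(gv)-\theta_0(v)\to0.\tag{13}$$

Since $s(gv)=s(v)$, the map $g$ induces an order-preserving bijection $I\mapsto I'$ from the gaps of $F_0$ to those of $F_1$. By (10) and (13), $\lambda(I')/\lambda(I)\to1$. So the derivatives of the maps $y_{I'}\circ y_I^{-1}$, extended by $1$ on $F_0$, form a positive continuous function. Let $h$ be its indefinite integral. Both sets are null, so $h\in\mathrm{Diff}$ and $h|I=y_{I'}\circ y_I^{-1}$ for every gap $I$. Thus $hf_0h^{-1}=f_1$.

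### If $hF_0=F_1$ for some $h\in\mathrm{Diff}$, then (9) holds

The intervals $J_v$ are the components of the complement in $(0,1)$ of the set of accumulation points of $F_i$. Hence $hJ_v=J_{gv}$ for an order automorphism $g$. Counting gaps inside $J_v$ gives $s(gv)=s(v)$. The parent of a nonempty $v$ is the last sequence of length $|v|-1$ preceding $v$. So $g$ preserves parents, order and parities, and has the form (11).

Apply the mean value theorem to the first and last gaps in $J_v$. The numbers
$$\frac{\kappa_{gv}}{\kappa_v}\cdot\frac{2+\theta_1(gv)}{2+\theta_0(v)}\qquad\text{and}\qquad\frac{\kappa_{gv}}{\kappa_v}$$
are both values of $h'$ on $J_v$. Uniform continuity of $\log h'$ gives (13).

If $\beta(v)=1$, then by (12) there is $e\in\{0,1\}$ such that every child $v^\frown(2j+e)$ has mismatch $1$. Choose $j\in\{0,1\}$ so that this child has $b_0=1$. Starting at the root, we obtain a branch $v_1\subset v_2\subset\cdots$ with
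$$\|v_n\|\le3,\qquad b_0(v_n)=1,\qquad b_1(gv_n)=0 .$$
Then $\theta_0(v_n)-\theta_1(gv_n)\ge\varepsilon(s(v_n))/4$. By (13), $x=\bigcup_ns(v_n)$ witnesses (9). ∎
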